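# Shattering begins at the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured since 2006 that the Gibbs measure of a sparse random constraint satisfaction problem shatters exactly at the reconstruction threshold of the corresponding tree. We prove this below condensation for proper $q$-colourings of $G(n,d/n)$, for every $q\ge3$, and for symmetric diluted spin models at positive temperature. Above the threshold, all but an exponentially small part of the measure lies in exponentially small clusters at linear Hamming distance. Stationary Glauber dynamics then retains its memory for an exponential time. No frozen variables and no large parameters are needed.

## 1. Results

### Models

Fix $q,k\ge2$. Let $\psi:[q]^k\to[0,\infty)$ be a random function with finitely many possible values, satisfying the following.

- **(A1)** Its law is invariant under permuting the arguments and under permuting the colours.
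- **(A2)** If any one argument is fixed, the average of $\psi$ over the others is $1$.
- **(A3)** $\xi(\nu):=\mathbb E\langle\psi,\nu^{\otimes k}\rangle\le1$ for every distribution $\nu$ on $[q]$.
- **(A4)** Either $\psi>0$, or $k=2$, $q\ge3$ and $\psi(c,c')=\frac q{q-1}1\{c\ne c'\}$.

Besides graph colouring, this covers the Potts antiferromagnet, the diluted $k$-spin glass ($k$-XORSAT), NAE-SAT and hypergraph colouring at any positive temperature.

A *factor* is a tuple $e=(\psi,v_1,\dots,v_k)$, and $\psi_e(x)=\psi(x_{v_1},\dots,x_{v_k})$. Let $\lambda$ be the law of a factor with independent uniform $v_j\in[n]$. Under $\mathbb P_\alpha$, the factors of $G$ form a Poisson process of intensity $\alpha n\lambda$. Put
$$w(x)=\prod_{e\in G}\psi_e(x),\qquad w(S)=\sum_{x\in S}w(x),\qquad Z=w([q]^n),\qquad \mu_G=w/Z .$$
Let $\mathbf G$ be $G$ conditioned on no factor repeating a variable, an event of probability $\Omega(1)$. For colourings, the underlying graph is within $o(1)$ of $G(n,d/n)$ in total variation, with $d=2\alpha$.

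The *condensation threshold* $\alpha_{\rm cond}$ is the supremum of those $\alpha_0$ such that $n^{-1}\log Z(\mathbf G)\to\log q$ in probability for all $\alpha<\alpha_0$.

In the *broadcast tree*, the root has a uniform colour and each variable has $\mathrm{Po}(k\alpha)$ child factors. A factor whose parent has colour $c$ draws $\psi$, and then colours its $k-1$ children with law $q^{1-k}\psi(c,\cdot)$. *Reconstruction* holds if, given the tree and its functions, the colours at depth $r$ carry information about the root that does not vanish as $r\to\infty$. This property is monotone in $\alpha$, with threshold $\alpha_{\rm rec}$.

### Main theorems

Let $\mathbf u$ be the uniform vector on $[q]$, and let $F(x)=n^{-1}(1\{x_v=x_w\}-1/q)_{v,w}$. In the Frobenius inner product,
$$\langle F(x),F(y)\rangle=\Big\|\frac1n\sum_v(\delta_{x_v}-\mathbf u)(\delta_{y_v}-\mathbf u)^T\Big\|^2$$
is the usual squared overlap. Call $\mu$ **$\zeta$-shattered** if there are sets $C_1,\dots,C_N\subseteq[q]^n$ such that:

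- **(S1)** $\mu(\bigcup_j C_j)\ge1-e^{-\zeta n}$;
- **(S2)** distinct sets are at Hamming distance at least $\zeta n$;
- **(S3)** $\mu(C_j)\le e^{-\zeta n}$ for all $j$;
- **(S4)** for each $j$ there is a matrix $A_j$ of norm $1$ with $\langle F(x),A_j\rangle\ge\zeta$ for all $x\in C_j$.

Condition (S4) says that clusters have nontrivial overlap: two independent samples from a cluster have mean squared overlap at least $\zeta^2$.

**Theorem 1.** Assume (A1)–(A4) and $\alpha<\alpha_{\rm cond}$.

(a) If $\alpha>\alpha_{\rm rec}$, there is $\zeta>0$ such that $\mu_{\mathbf G}$ is $\zeta$-shattered with high probability (w.h.p.).

(b) If $\alpha<\alpha_{\rm rec}$, then for every $\zeta>0$, w.h.p. $\mu_{\mathbf G}$ is not $\zeta$-shattered.

Let $X_t$ be stationary Glauber dynamics, with each variable updated at rate $1$. Given $\mathbf G$, put $\mathrm{Corr}(t)=\mathbb E\langle F(X_0),F(X_t)\rangle$.

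**Theorem 2.** In case (a), w.h.p. $\mathrm{Corr}(t)\ge\zeta^2/2$ for all $t\le e^{\zeta n/2}$. In case (b), if $\psi>0$, then for every $\eta>0$ there is a constant $t$ with $\mathrm{Corr}(t)\le\eta$ w.h.p.

The new content is case (a). Case (b) follows by standard arguments and shows that the threshold is exact. We do not treat $k$-SAT, which violates (A2), or regular graphs.

### Previous work

The conjecture comes from Mézard–Montanari [MM], Montanari–Semerjian [MS] and Krzakala et al. [KMRSZ]. See also [DM, §4] and [SZ]. Its dynamical form is still stated as a conjecture in [JNZ]. The best earlier results that I know of are these.

- Achlioptas and Coja-Oghlan [AC] proved shattering of colourings for $(1+o_q(1))q\log q\le d\le(2-o_q(1))q\log q$. This matches reconstruction to leading order, as does [MRT] for other models.
- Molloy [Mo] located the freezing threshold, $q(\log q+\log\log q+1+o_q(1))$.
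- Sly and Zhang [SZ] proved reconstruction at $q(\log q+\log\log q+\beta^*)$ with $\beta^*<1$, for large $q$. They suggested that colourings are clustered between this point and freezing.
- For $k$-SAT with large $k$, at density $\frac{2^k}k(\log k+\log\log k+c)$, Wang, Yin, Yu and Zhang [WYYZ] recently proved shattering for $c\ge\log(34/13)\approx0.961$, which is below freezing. They locate reconstruction at $c\approx0.871$ and leave the gap open.
- The exact threshold is known for zero-temperature XORSAT, where reconstruction is the same as freezing [AM, IKKM].
- The inequalities of [MS] show that relaxation times diverge with the point-to-set length. They do not give exponential bottlenecks at the threshold.

Since $d_{\rm cond}\sim2q\log q$ [BCHRV], Theorem 1 establishes in particular the clustered phase suggested in [SZ].

### Method

We start from the idea used by Coja-Oghlan, Galanis, Goldberg, Ravelomanana, Štefankovič and Vigoda [CGG+] for the Potts ferromagnet, building on [BC]. If a fixed point of Belief Propagation (BP) has no reconstruction *inside* it, then planting shows that it describes a set of configurations with the Bethe weight, even when that set is exponentially subdominant.

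We apply this to the exponentially many random fixed points obtained by running BP from a typical configuration (§4). We then show that a $\delta$-neighbourhood of such a fixed point has only $\exp(O(n\delta^2/\log^2(1/\delta)))$ times its weight (§5). So there are few competing fixed points nearby. Adding factors eliminates competitors at a rate of order $\delta^2$, and the logarithmic gain makes them die out in finite time (§6).

## 2. The tree

We identify a channel with input set $[q]$ with the law $\pi$ of its posterior $m$ under the uniform prior. Put $U(\pi)=\mathbb E|m|^2$. If an observation is refined, the posterior changes by a martingale increment, whose mean square is the increase of $U$.

For a given offspring law, let $T\pi$ be the law of the root posterior in the depth-one tree whose leaves are observed through $\pi$. One factor contributes the likelihood
$$Y(c)=\sum_{\tau_2,\dots,\tau_k}\psi(c,\tau_2,\dots,\tau_k)\prod_{j\ge2}m_j(\tau_j).$$
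Expectations involving $Y$ are taken with independent $\psi$ and $m_j\sim\pi$. Thus $\mathbb EY(c)=1$.

Iterating $T$ from the perfect channel gives a colour-symmetric fixed point, which is nontrivial exactly when reconstruction holds. In that case
$$\mathbb E\,YY^T\text{ is positive definite},\tag{2.1}$$
because this matrix commutes with colour permutations and $Y$ is not almost surely a constant vector.

A channel $W$ is *less noisy* than $W'$ if and only if $\chi^2(PW\|QW)\ge\chi^2(PW'\|QW')$ for all input laws $P,Q$ [MP]. This order is preserved by precomposition, by products [PW], and by mixtures with revealed label. Hence every $T$ preserves it. Consequently, **if $T\pi$ is less noisy than a nontrivial $\pi$, then reconstruction holds**. This use of the order follows [GP].

**Lemma 2.1.** If colourings reconstruct with $\mathrm{Po}(d)$ offspring and $d'>d$, then $\psi^\theta=(1-\theta)\psi+\theta$ reconstructs with $\mathrm{Po}(d')$ offspring for small $\theta>0$.

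*Proof.* Let $\pi$ be the fixed point at $d$, and let $f$ be the probability that $m$ is a point mass. Here $Y(c)=\frac q{q-1}(1-m(c))\le\frac32$.

*Case $f=0$.* We first show that $\mathbb E[1/\min_c Y(c)]<\infty$. For $0<s\le1$ and $K\ge1$, put $W_c=\min\{K,(1-m(c))^{-s}\}$ and $a(K)=\mathbb EW_1$.

In the fixed-point equation, the posteriors $m_i$ of the $N$ children are independent up to a density at most $(3/2)^N$. For $c=2,3$ we have $1-m(1)\ge q^{-1}\prod_i(1-m_i(c))$. One of $m_i(2),m_i(3)$ is at most $1/2$. Therefore
$$W_1^2\le q^2\prod_i2(W_{i,2}+W_{i,3}),\qquad\text{and so}\qquad \mathbb EW_1^2\le q^2e^{6d\,a(K)}.\tag{2.2}$$
Choose $\eta$ with $\mathbb P(1-m(1)<\eta)\le e^{-18d}/(4q^2)$, and then $s$ with $\eta^{-s}\le2$. By Cauchy–Schwarz, $a(K)\le3$ implies $a(K)\le5/2$. Since $a$ is continuous and $a(1)=1$, we get $a(\infty)\le3$. Using (2.2) with $K=\infty$, we can double $s$ until it is at least $1$. This proves the claim.

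The $\chi^2$-divergence through one $\psi^\theta$-factor is
$$h^\theta=(1-\theta)^2\,\mathbb E\frac{\langle P-Q,Y\rangle^2}{(1-\theta)\langle Q,Y\rangle+\theta}.$$
By dominated convergence, $|h^\theta-h^0|=o_\theta(1)|P-Q|^2$ uniformly in $P,Q$. By (2.1), $h^0\ge c|P-Q|^2$. So for small $\theta$, a soft factor is less noisy than a hard factor erased with probability $1-d/d'$. The criterion above applies.

*Case $f>0$.* Then $f=(1-e^{-df/(q-1)})^{q-1}$. The function $g(x)=(1-e^{-d'x/(q-1)})^{q-1}$ has $g(f)>f$ and $g(1)<1$. By the mean value theorem there is $x\in(f,1)$ with $g(x)>x$ and $g'(x)<1$.

Use the following recursive decoder. A variable outputs $c$ if the set of colours output by its children is exactly $[q]\setminus\{c\}$, and otherwise outputs nothing. Suppose each child is correct with probability $x$ and wrong with probability $\varepsilon$.

The number of children outputting the parent's colour is Poisson with mean $\lambda_1\le d'\varepsilon/(q-1)+O(\theta)$. For each other colour the mean is $\lambda_2=d'x/(q-1)+O(\varepsilon+\theta)$. So the parent is correct with probability $g(x)+O(\varepsilon+\theta)$, and wrong with probability at most
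$$(q-1)\lambda_1e^{-\lambda_2}(1-e^{-\lambda_2})^{q-2}\le g'(x)\varepsilon+O(\varepsilon^2+\theta).$$
Take $\varepsilon_0<x$ small and then $\theta$ small. Erasing outputs at random, we keep the success probability equal to $x$ and the error probability at most $\varepsilon_0$ at every depth. ∎

**From here until §7, $\psi>0$ and $\alpha>\alpha_{\rm rec}$.** Fix $k\alpha_{\rm rec}<d_0<d_1<d_2<k\alpha$.

**Lemma 2.2.** For large $D$, reconstruction holds with $\mathrm{Bin}(D-1,d_1/D)$ offspring.

*Proof.* Let $\pi$ be the fixed point for $\mathrm{Po}(d_0)$, and let $h_N$ be the $\chi^2$-divergence through $N$ factors. It increases with $N$, and $h_0=0$, $h_1\ge c|P-Q|^2$, $h_N\le C^N|P-Q|^2$.

Replacing $\mathrm{Po}(d_0)$ by $\mathrm{Po}(d_1)$ raises $\mathbb Eh_N$ by at least $(e^{-d_0}-e^{-d_1})h_1$. Replacing $\mathrm{Po}(d_1)$ by the binomial changes it by $o_D(1)|P-Q|^2$. Apply the criterion. ∎

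Fix a large $D$. Let $T_p$ be the operator for $\mathrm{Bin}(D-1,p)$ offspring, and let $\pi_p$ be its limit from the perfect channel.

**Lemma 2.3.** There are $p_0<p_1$ in $[d_1/D,d_2/D]$ such that $T_p^r\pi_s\to\pi_p$ as $r\to\infty$ whenever $p_0\le s\le p\le p_1$. Moreover, $U(\pi_p)$ is continuous on $[p_0,p_1]$.

*Proof.* Choose an interior point $p_0$ at which the monotone function $U(\pi_p)$ has a finite derivative.

Consider the depth-$\ell$ tree with leaves observed through $\pi_{p_0}$. For a leaf $w$, let $R_c$ be the root posterior when the input at $w$ is replaced by $\delta_c$. Put
$$\mathrm{osc}_w=\max_{c,c'}|R_c-R_{c'}|,\qquad S_\ell=\mathbb E\sum_w\mathrm{osc}_w^2 .$$
Given the other inputs, the colour of $w$ has a law $Q$ whose entries are bounded below. An input $m$ at $w$ produces the root posterior $\sum_cQ(c)m(c)R_c/\langle Q,m\rangle$. This has two consequences, with constants independent of $\ell$.

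1. Refining the input at $w$ from $m$ to $m'$ raises $U$ at the root by at most $C\,\mathbb E[\mathrm{osc}_w^2]\,\mathbb E|m-m'|^2$.
2. If $w$ has no input, attaching one new factor raises $U$ by $\mathbb E\big[|\sum_cQ(c)Y(c)(R_c-\bar R)|^2/\langle Q,Y\rangle\big]$, where $\bar R=\sum_cQ(c)R_c$. By (2.1), this is at least $c\,\mathbb E\,\mathrm{osc}_w^2$.

For $p\ge p_0$ we have $U(\pi_p)\ge U(T_p^L\pi_{p_0})$, with equality at $p_0$. The derivative of the right side at $p_0$ is a sum of nonnegative gains from attaching one factor. Keep only the gains at childless variables. By item 2, the derivative is at least $c\sum_{\ell<L}S_\ell$. Hence $\sum_\ell S_\ell<\infty$, and we can fix $\ell$ with $CS_\ell<1/4$.

The channels $T_p^r\pi_{p_0}$ increase under refinement to a fixed point $\tilde\pi$, of which $\pi_p$ is a refinement. Let $\Delta=U(\pi_p)-U(\tilde\pi)$. Refine the depth-$\ell$ inputs one at a time from $\tilde\pi$ to $\pi_p$. If $p_1$ is close to $p_0$, all inputs involved are close in $L^2$ to inputs of law $\pi_{p_0}$. Item 1 then gives $\Delta\le\Delta/2$, so $\tilde\pi=\pi_p$. The claim for $s>p_0$ follows by monotonicity.

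Finally, $U(\pi_p)$ is both an increasing and a decreasing limit of continuous functions of $p$. ∎

Let $\Lambda(t)=t\log t$. With independent inputs from $\pi_p$ and $N\sim\mathrm{Bin}(D,p)$, set $z=\langle\psi,m_1\otimes\dots\otimes m_k\rangle$ and $z_*=q^{-1}\sum_c\prod_{j\le N}Y_j(c)$. The *Bethe free energy* is
$$B(p)=\log q+\mathbb E\Lambda(z_*)-(k-1)\frac{pD}k\,\mathbb E\Lambda(z).$$

**Lemma 2.4.** On $[p_0,p_1]$, $B'(p)=\frac Dk\mathbb E\Lambda(z)$.

*Proof.* Regard the formula for $B$ as a polynomial in $p$ and in the input law $\pi$. Singling out one factor writes $z_*=z'z$. Under the tilt by $z'$, the first input of $z$ has law $T_p\pi$. Also $\Lambda(z'z)=z'\Lambda(z)+z\Lambda(z')$, and the last term is linear in each input of the chosen factor.

It follows that at a fixed point the first variation in $\pi$ vanishes among laws of mean $\mathbf u$. It also follows that the partial derivative in $p$ is $(D-(k-1)D/k)\,\mathbb E\Lambda(z)$.

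For $p'>p$, the law $\pi_{p'}$ is a martingale refinement of $\pi_p$. By Taylor's theorem, terms of order $j$ in $\pi_{p'}-\pi_p$ are $O(\Delta^j)$, where $\Delta=U(\pi_{p'})-U(\pi_p)$. So
$$B(p')-B(p)=(p'-p)\tfrac Dk\mathbb E\Lambda(z)+O((p'-p+\Delta)^2).$$
Sum over fine partitions, using that $U(\pi_p)$ is monotone and continuous. ∎

## 3. A bounded-degree model

Give each variable $D$ *stubs* and each factor $k$ *slots*; both are called *ports*. Factors arrive one at a time, and $G_p$ consists of the first $\lfloor pDn/k\rfloor$, for $p\le p_1$. A *node* is a variable or a factor, and an *incidence* is a matched slot and stub. For a node $X$, write $x_X$ for its colour or its tuple of colours.

Under the null law $\mathsf Q$, each factor draws $\psi$ and takes $k$ uniformly random free stubs. Under the planted law $\mathsf P$, first draw $\sigma\in[q]^n$ uniformly. Each factor then draws $\psi$ and a pattern $\tau$ with law $q^{-k}\psi$, and slot $j$ takes a uniformly random free stub of colour $\tau_j$. (Stubs run out with exponentially small probability.)

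Suppose the colour frequencies of the variables and of the slots are $\mathbf u+o(1)$. Then Stirling's formula gives
$$\mathsf P(\sigma,G_p)=e^{o(n)}q^{-n}w(\sigma)\,\mathsf Q(G_p).\tag{3.1}$$

**Conventions.** Fix an arbitrary sequence $c_n\to0$ with $c_n\ge n^{-1/2}$. Events are *overwhelming* if they fail with probability $e^{-\omega(c_nn)}$. Given countably many such sequences of events, we may impose a slowly growing number of them. In particular, an error that is below each fixed $\eta>0$ with probability $1-e^{-\Omega(n)}$ is $o(1)$ with overwhelming probability.

Constants $c,C$ never depend on $(c_n)$. For arrays, $\|y\|^2=n^{-1}\sum_i|y_i|^2$.

### Typical pairs

A *state* $m$ assigns a distribution $m_{v\to a}$ to each incidence. It determines likelihoods $Y_{a\to v}$ as in §2, and *beliefs*
$$b_v\propto\prod_aY_{a\to v},\qquad b_a\propto\psi_a\prod_vm_{v\to a}.$$
For an incidence $i$ at $v$, put $b_i=b_v$. A BP step replaces $m_{v\to a}$ by the normalisation of $\prod_{a'\ne a}Y_{a'\to v}$. After one step all entries are bounded below by a fixed positive constant, and we only consider such states.

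Under $\mathsf P$, the pair $(G_p,\sigma)$ converges locally to the broadcast tree with root degree $\mathrm{Bin}(D,p)$ and offspring $\mathrm{Bin}(D-1,p)$. On this tree, $r$ steps of BP started from $m_{v\to a}=\delta_{\sigma_v}$ compute posteriors given the colours at depth $r$. By reverse martingale convergence, they tend to a BP fixed point $m^*$. Given the tail $\sigma$-field, the colouring is the Markov field with beliefs $b^*$.

Call $(x,m)$ **$\varepsilon$-typical** on $G_p$ if the empirical neighbourhood law of $(G_p,x,m)$ is within $\varepsilon$ of the law of this tree marked by $(\sigma,m^*)$, in a fixed metric for local weak convergence. *Typical* means $o(1)$-typical. Write $H$ for entropy, and for an array $\beta$ of distributions put
$$\Phi(\beta)=\sum_vH(\beta_v)+\sum_a\big(H(\beta_a)+\langle\beta_a,\log\psi_a\rangle\big)-\sum_iH(\beta_i).$$
Typical pairs have the following properties.

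- **(T1)** The BP equations hold up to $o(1)$ in mean.
- **(T2)** For each $\eta>0$ there is $\zeta>0$ such that typical pairs whose configurations are within Hamming distance $\zeta n$ satisfy $\|m-m'\|\le\eta+o(1)$. Indeed, $m$ is approximated by a bounded number of BP steps from $x$. In particular, $x$ determines $m$ up to $o(1)$.
- **(T3)** $\Phi(b)=nB(p)+o(n)$. Indeed, at a fixed point $\Phi(b)=\sum_v\log(qz_{*,v})-(k-1)\sum_a\log z_a$, and the broadcast law tilts independent inputs by $z_*$ or by $z$.

Let $m_p(x)$ be the result of $r_n$ BP steps on $G_p$ started from $x$, with beliefs $b_p(x)$. Let $\mathcal P\subset[p_0,p_1]$ be countable and dense, and contain both endpoints.

Local statistics concentrate exponentially under $\mathsf P$, by Hoeffding's inequality for the colours and patterns and by bounded differences for the matchings. Let $r_n\to\infty$ slowly. Then with overwhelming probability the pairs $(\sigma,m_p(\sigma))$, $p\in\mathcal P$, are *jointly typical*: their joint neighbourhood law, including arrival times, converges to that of the limit tree.

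### Two tools

Suppose the incidences carry labels and the nodes are partitioned into classes, with at most $\sqrt n$ labels and classes. Suppose that nodes in one class are of the same kind, have the same function $\psi$, and have the same label at each port. A *rewiring* rematches slots to stubs within each label.

The *profile* $\beta$ of $x$ assigns to each node $X$ the empirical law of $x_{X'}$ over the nodes $X'$ in its class. It assigns to each incidence the empirical colour law over its label. There are $e^{o(n)}$ profiles.

**Lemma 3.1.** Under a uniform rewiring, the expected weight of the configurations with a feasible profile $\beta$ is $e^{\Phi(\beta)+o(n)}$.

*Proof.* Up to factors $e^{o(n)}$, there are $e^{\sum H(\beta_v)}$ choices of colours and $e^{\sum H(\beta_a)}$ choices of patterns. The rewiring is consistent with a given choice with probability $e^{-\sum H(\beta_i)}$. The weight is $e^{\sum\langle\beta_a,\log\psi_a\rangle}$. ∎

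This count is standard; compare [Bo, BoC]. The next lemma expresses the absence of reconstruction inside a state.

**Lemma 3.2.** Let $\mathcal M$ be a set of states on $G_p$. Let $S(\varepsilon)$ be the set of $x$ that form an $\varepsilon$-typical pair with some $m'\in\mathcal M$. For each $\varepsilon_n\to0$ there is $\varepsilon_n'\to0$ such that $w(S(\varepsilon_n))\le2w(S')$. Here $S'$ is the set of $x$ that form an $\varepsilon'_n$-typical pair with some $m'\in\mathcal M$ satisfying
$$\sum_{\text{classes }A}\Big|\sum_{X\in A}(\delta_{x_X}-b'_X)\Big|_1\le\varepsilon_n'n.\tag{3.2}$$

*Proof.* Fix $\eta>0$. Call $x\in S(\varepsilon_n)$ *bad* if the left side of (3.2) exceeds $\eta n$ for every such $m'$.

Choose $r$ large. By typicality, $b'_X$ is on average close to the Gibbs law of $x_X$ given the colours outside the $r$-ball of $X$. So a bad $x$ has $\pm1$-valued functions $s_X$, depending only on the class of $X$, with $\sum_X\kappa_X>\eta n/2$, where
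$$\kappa_X=s_X(x_X)-\mu(s_X\mid x\text{ outside the }r\text{-ball of }X).$$

Mark nodes independently with a small probability $\gamma$. Call a marked node a *centre* if there is no other mark within distance $2r+4$. For each bad $x$, the following two statements hold with probability $1-o(1)$ over the marks.

First, the sum of $\kappa_X$ over the centres exceeds $\gamma\eta n/4$. Indeed, its mean is at least $\gamma\eta n/2-C_r\gamma^2n$ and its variance is $O(n)$.

Second, resampling the balls around the centres from the Gibbs measure gives an element of $S(\varepsilon_n^+)$ with probability at least $1/2$, for a suitable $\varepsilon_n^+\to0$. Indeed, on the limit tree this resampling preserves the law of $(\sigma,m^*)$, because the law of $\sigma$ given $m^*$ is a Gibbs measure.

Now fix the marks and the colours outside these balls. The balls are then independent. By Hoeffding's inequality and a union bound over the $e^{o(n)}$ choices of $(s_X)$, the first statement has conditional Gibbs probability at most $e^{-c_\eta n}$. Summing over the outside colours and averaging over the marks gives
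$$w(\text{bad})\le4e^{-c_\eta n}w(S(\varepsilon_n^+)).$$

Iterate the enlargement $\varepsilon_n\mapsto\varepsilon_n^+$. Nonempty sets have weight between $e^{-Cn}$ and $e^{Cn}$, so within boundedly many steps some step increases the weight by at most $e^{c_\eta n/2}$. At that step at most half of the weight is bad. Finally, let $\eta\to0$ slowly. ∎

## 4. A typical state has the Bethe weight

Fix $p\in\mathcal P$, and write $m=m_p(\sigma)$, with beliefs $b$.

The depth-$0$ *type* of a factor is $\psi_a$. That of a variable is its colour $\sigma_v$ and its set of used ports. The depth-$R$ *label* of an incidence consists of its two port numbers and the depth-$(R-1)$ types of its ends. The depth-$R$ type of a node consists of its depth-$(R-1)$ type and the depth-$R$ labels at its ports.

Use the types as classes. By induction on depth, rewiring preserves all types up to depth $R$. It also preserves $\mathsf P$. Hence, **given the depth-$R$ types, $G_p$ is a uniform rewiring**.

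Take $R_n=10r_n$, with $r_n$ growing so slowly that there are at most $\log n$ types and labels of depth $3R_n$. For $R\ge R_n-2$, the type of a node determines $m$ on its neighbourhood of any fixed radius.

**Proposition 4.1.** With overwhelming probability,

> **(L)** the configurations that form a typical pair with $m$ have weight at least $e^{nB(p)-o(n)}$.

*Proof.* Condition on the depth-$R_n$ types of a typical $(G_p,\sigma)$.

There is a feasible profile $\beta$ within $o(1)$ of $b$ in mean. To see this, sample colours from the $b_v$ and patterns from the $b_a$ independently. By (T1), all but $o(n)$ slots can be matched to stubs of the same label and colour. Match the rest within their labels. By Lemma 3.1 and (T3), the profile $\beta$ has expected weight $e^{nB(p)+o(n)}$.

Now plant: choose $(\hat G,\hat x)$ uniformly among pairs of a rewiring and a configuration with profile $\beta$. Given the colours and patterns, $\hat G$ is a uniform rewiring for the labels refined by colour.

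Explore $\hat G$ from a uniform root to a fixed depth. With probability $1-o(1)$ we meet no cycle, and no node at which $\beta$ is far from $b$. A factor $a$ entered through a slot of colour $c$ has, given its class, pattern law $\beta_a(\cdot\mid c)+o(1)$. So $\hat x$ is locally the Markov field with beliefs $b$, up to $o(1)$. The same holds jointly for two independent roots. Therefore $(\hat x,m)$ is typical on $\hat G$ w.h.p.

For a rewiring, let $W$ be the weight of the configurations of profile $\beta$ that are $\varepsilon_n$-typical with $m$, where $\varepsilon_n\to0$ slowly. All configurations of profile $\beta$ have equal weight. So we have shown that $\mathbb EW=e^{nB(p)+o(n)}$, and that the law of $\hat G$ is within $o(1)$ of the uniform law biased by $W$.

Apply Lemma 3.2 on $\hat G$, with $\mathcal M=\{m\}$ and with the classes refined by $\hat x$. Every element of $S'$ has refined profile $b+o(1)$. Lemma 3.1 and Markov's inequality now give $W(\hat G)\le e^{nB(p)+o(n)}$ w.h.p.

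The biased law gives mass at most $1/4$ to $\{W<\mathbb EW/4\}$. It therefore gives mass at least $1/2$ to $\{\mathbb EW/4\le W\le e^{o(n)}\mathbb EW\}$. Undoing the bias,
$$\mathbb P(W\ge\mathbb EW/4)\ge e^{-o(n)}.$$
By bounded differences for uniform permutations, a uniform rewiring is, with overwhelming probability, within $o(n)$ changed incidences of this event. Such changes preserve typicality and alter weights by $e^{o(n)}$. ∎

## 5. Its neighbourhood is barely heavier

**Proposition 5.1.** There is $\delta_0>0$ such that, with overwhelming probability,

> **(U)** for every fixed $\delta<\delta_0$ and every $\varepsilon_n\to0$, the configurations that form an $\varepsilon_n$-typical pair with some state satisfying $\|b'-b\|\le\delta$ have weight at most
> $$\exp\Big(nB(p)+\frac{Cn\delta^2}{\log^2(1/\delta)}+o(n)\Big).$$

Here and below, norms of beliefs refer to the variable beliefs.

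Given variable marginals $g=(g_v)$, let $\beta_a(g)$ maximise $H(\beta)+\langle\beta,\log\psi_a\rangle$ among laws with these marginals. It equals $\psi_a$ times a product of one-variable functions, and it is smooth in positive $g$. Let $\Psi(g)$ be the value of $\Phi$ at $\beta_v=\beta_i=g_v$ and $\beta_a=\beta_a(g)$.

BP fixed points are critical points of $\Psi$, because $\prod_am_{v\to a}\propto b_v^{d_v-1}$, where $d_v$ is the degree. Thus $\|\nabla\Psi\|=o(1)$ at the beliefs of any typical pair. Define
$$K(y)=\Psi(b)+\langle\nabla\Psi(b),y\rangle-\Psi(b+y)=\sum_aK_a-\sum_v(d_v-1)K_v,$$
where $K_v=\mathrm{KL}(b_v+y_v\|b_v)$ and $K_a=\mathrm{KL}(\beta_a(b+y)\|\beta_a(b))$. We only use $y$ for which the entries of $b+y$ are bounded below. All these local terms then have bounded third derivatives.

We need one more property of the graph. With overwhelming probability,
$$\text{every set of }N\le cn\text{ nodes spans at most }N+\frac{CN}{\log(n/N)}+o(n)\text{ incidences}.\tag{5.1}$$
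Indeed, given balanced colours and patterns, the expected number of $N$-sets spanning $N+e$ incidences is at most $(Cn/N)^N2^{kN}(CN/n)^{N+e}\le C^N(N/n)^e$.

**Lemma 5.2.** Assume (5.1), and let $\delta$ be small. If the support of $y$ and its adjacent factors comprise at most $\delta^{1/2}n$ nodes, then
$$K(y)\ge-C\delta^cn\|y\|^2-o(n).$$

*Proof.* By data processing, $g_a:=K_a-\max_{v\in a}K_v\ge0$. Moreover, for variables $v,w$ in distinct slots of $a$,
$$K_v+K_w\le(2-c)K_a .$$
To see this, let $f$ be the density ratio on the two slots, and $K'\le K_a$ the corresponding divergence. By the chain rule and Pinsker's inequality, $2K'-K_v-K_w$ is at least a constant times the sum of the squared distances from $f$ to the functions of each single coordinate. This is at least $c|f-1|^2\ge c'K'$.

Hence there is $\vartheta<1$ with the following property. If the second largest $K_v$ among the slots of $a$ is at least $\vartheta$ times the largest, then $g_a\ge c\max_{v\in a}K_v$.

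For $t>0$, let $V_t=\{v:K_v>t\}$, and let $\Gamma_t$ be the graph spanned by $V_t$ and its adjacent factors. Let $\mathrm{tr}(t)$ be its number of tree components. Let $\mathrm{ex}(t)$ be the number of edges minus the number of nodes of its 2-core. Then $\Gamma_t$ has $\mathrm{tr}(t)-\mathrm{ex}(t)$ more nodes than edges. Integrating over $t$ gives
$$K(y)=\mathcal G-\int\mathrm{ex}(t)\,dt,\qquad\text{where }\ \mathcal G=\int\mathrm{tr}(t)\,dt+\sum_ag_a.\tag{5.2}$$

The *neighbours* of $v$ are the variables in the other slots of its factors. Call $v$ a *peak* if no neighbour has $K_w>K_v/\vartheta$. If a peak has a neighbour with $K_w\ge\vartheta K_v$, their common factor has $g_a\ge cK_v$. Otherwise $v$ is the only variable of a tree component of $\Gamma_t$ for $\vartheta K_v\le t<K_v$. Thus
$$\sum_{\text{peaks}}K_v\le C_0\,\mathcal G.\tag{5.3}$$

Suppose the 2-core of $\Gamma_t$ has $N$ nodes. At least $N/(D+1)$ of them are variables. At most $2\,\mathrm{ex}(t)$ have core degree three or more, and at most $Cj\,\mathrm{ex}(t)$ lie within distance $4j$ of those. Every other core node has at most $8j+1$ core nodes within distance $4j$. So we can greedily select at least $N/(Cj)-C\,\mathrm{ex}(t)$ core variables at mutual distance more than $4j$ in $\Gamma_t$.

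By (5.1), $N\ge c\log(1/\delta)\,\mathrm{ex}(t)-o(n)$. Take $j=\lfloor c'\log(1/\delta)\rfloor$ with $c'$ small. Then we select at least $C_0\,\mathrm{ex}(t)-o(n)$ variables.

From each selected variable, move repeatedly to a neighbour whose value is larger by a factor exceeding $1/\vartheta$. Stop at a peak or after $j$ moves. The walks stay in $\Gamma_t$, so their endpoints are distinct. Therefore
$$C_0\,\mathrm{ex}(t)\le\#\{\text{peaks in }V_t\}+|V_{t\vartheta^{-j}}|+o(n).$$
Integrate over the bounded range of $t$, and use (5.2), (5.3) and $K_v\le C|y_v|^2$. ∎

*Proof of Proposition 5.1.* By Lemma 3.1 and Markov's inequality, the following holds with overwhelming probability: for every $R\in[R_n,2R_n]$, every depth-$R$ profile $\beta$ has weight at most $e^{\Phi(\beta)+o(n)}$. Assume this, (5.1), and that $(\sigma,m)$ is typical.

By Lemma 3.2, we need only consider typical $(x,m')$ that satisfy (3.2) for the depth-$2R_n$ types. It suffices to bound $\Phi$ of the profile of each such $x$ at one depth $R$.

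*Step 1: choice of depth.* Let $\Pi_R$ denote averaging over depth-$R$ types. The numbers $\|\Pi_Rb'\|^2$ increase with $R$ and are bounded. So some $R\in[R_n,2R_n]$ has $\|\Pi_{R+2}b'-\Pi_{R-2}b'\|=o(1)$. Put $\bar b=\Pi_Rb'$.

Consider paths of length at most two, with prescribed ports, from a node or incidence $X$ to a variable $w$. Their partition by the depth-$R$ type or label of $X$ lies between their partitions by the types of $w$ at depths $R-2$ and $R+2$. Hence, in mean square,
$$\text{the average of }b'_w\text{ over the class of }X\text{ is }\bar b_w+o(1).\tag{5.4}$$

By (3.2), (T1) and (5.4), all one-variable marginals of the profile $\beta$ of $x$ equal $\bar b+o(1)$. Put $y=\bar b-b$. Then
$$\Phi(\beta)\le\Psi(\bar b)+o(n)=nB(p)-K(y)+o(n).\tag{5.5}$$

*Step 2: $y$ is nearly in the kernel of the Hessian.* Let $\Delta=b'-b$, so that $y=\Pi_R\Delta$ and $\|y\|\le\delta$. Let $\mathcal H$ be the Hessian of $K$ at $0$. Both $b$ and $b'$ are critical for $\Psi$ up to $o(1)$. So, up to an error that is $o(1)$ in mean,
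$$|(\mathcal H\Delta)_v|\le C\sum_{w\in N[v]}|\Delta_w|^2,$$
where $N[v]$ consists of $v$ and its neighbours.

Let $E_v$ be the average of this sum over the class of $v$. The coefficients of $\mathcal H$ at $v$ are determined by its type. Averaging and using (5.4), we obtain
$$|(\mathcal Hy)_v|\le CE_v+o(1),\qquad|y_v|^2\le E_v,\qquad\sum_vE_v\le C\delta^2n,\tag{5.6}$$
with the $o(1)$ again in mean.

*Step 3: localisation.* The set $S=\{v:E_v>\delta\}$ has size at most $C\delta n$. Let $\chi$ equal $1$ on $S$ and its neighbours, and decrease linearly to $0$ over distance $\ell=c\log(1/\delta)$. For small $c$, Lemma 5.2 applies to $\chi y$.

The local terms of $K(y)$ and $K(\chi y)$ that involve $S$ are equal. In all other terms, $|y_v|\le\delta^{1/2}$. Taylor expansion gives
$$2K(y)-2K(\chi y)=y^T\mathcal Hy-(\chi y)^T\mathcal H(\chi y)+O(\delta^{5/2}n).$$
By the IMS localisation identity, the difference of the quadratic forms is
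$$\sum_v(1-\chi_v^2)\langle y_v,(\mathcal Hy)_v\rangle+\frac12\sum_{v,w}(\chi_v-\chi_w)^2y_v^T\mathcal H_{vw}y_w .$$
The first sum is $O(\delta^{5/2}n)+o(n)$ by (5.6). The second is $O(\delta^2n/\ell^2)$. Together with Lemma 5.2, this gives $K(y)\ge-Cn\delta^2/\log^2(1/\delta)-o(n)$. Substitute in (5.5) and sum over depths and profiles. ∎

## 6. Nearby states die out

Call $x$ **$p$-good** if $(x,m_p(x))$ is typical and satisfies (L) and (U) on $G_p$, with the error terms obtained above. This depends only on $(G_p,x)$. Call $x$ **good** if it is jointly typical and is $p$-good for all $p$ in a slowly growing finite subset exhausting $\mathcal P$. Then $\sigma$ is good with overwhelming probability.

For a factor $e=(\psi,v_1,\dots,v_k)$, put $z_b(e)=\langle\psi,b_{v_1}\otimes\dots\otimes b_{v_k}\rangle$. Let $\mathbb E_p$ average over $\psi$ and over the variables of independent uniform free stubs of $G_p$. Define
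$$\rho_p(b,b')^2=\mathbb E_p(z_b-z_{b'})^2,\qquad\|y\|_{\rm free}^2=\mathbb E_p|y_{v_1}|^2,$$
and write $\rho_p(x,x')=\rho_p(b_p(x),b_p(x'))$. Clearly $\rho_p(b,b')\le C\|b-b'\|$.

**Lemma 6.1.** There is $a\in(0,1)$ such that the beliefs of typical pairs satisfy the following, for small fixed $\delta$.

(i) $\|b'-Lb\|_{\rm free}\le C\rho_p(b,b')$ for some $q\times q$ matrix $L$ of norm at most $C$.

(ii) If $\|b'-b\|_{\rm free}\le\delta$, then $\|b'-b\|^2\le C\delta^2\log^{1-a}(1/\delta)+o(1)$.

Consequently, the typical beliefs in a $\rho_p$-ball of radius $\delta$ split into $O_\delta(1)$ groups, each of squared $\|\cdot\|$-diameter at most $C\delta^2\log^{1-a}(1/\delta)$.

*Proof.* (i) Write $z_b=\langle b_{v_1},Y\rangle$ and $z_{b'}=\langle b'_{v_1},Y'\rangle$. By (2.1) and typicality, $M=\mathbb E_pY'Y'^T$ has a bounded inverse. With $L=M^{-1}\mathbb E_pY'Y^T$, we have
$$b'_v-Lb_v=M^{-1}\mathbb E_p[Y'(z_{b'}-z_b)\mid v_1=v].$$

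(ii) Only the variables with no free stub need attention. In the limit tree they form subcritical components, since $kDp^{D-1}<1$ for large $D$. Components of size above $\ell=C\log(1/\delta)$ therefore contain at most $(\delta^2+o(1))n$ variables.

Take any other component, together with its factors and the set $\partial$ of adjacent variables that have a free stub. Apart from $o(n)$ exceptions this is a tree. By (T1), up to errors that are $o(1)$ in mean, $b$ and $b'$ are its Gibbs marginals under two external fields $h,h'$ on $\partial$. Interpolating the fields gives $b'-b=\Sigma(h'-h)$, where $\Sigma$ is an averaged covariance matrix of colour indicators.

Since $\psi>0$, covariances on a tree decay exponentially with distance, uniformly in the fields. There are at most $\min\{C\ell,(kD)^j\}\le(C\ell)^{1-a}(kD)^{aj}$ variables at distance $j$ from a given one. So $\|\Sigma\|\le C\ell^{1-a}$ for small $a$.

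The block $\Sigma_{\partial\partial}$ is bounded below on centred fields, as one sees by conditioning on everything except one boundary variable per factor. Hence
$$|b'-b|^2\le\|\Sigma\|\,(h'-h)^T\Sigma(h'-h)\le C\ell^{1-a}\,|(b'-b)_\partial|^2 .$$
Sum over the components, noting that each variable borders at most $D$ of them.

For the last claim, take a $\delta$-net of the matrices $L$. ∎

Put $\varphi(\delta)=\delta^2/\log^{1+a}(1/\delta)$.

**Proposition 6.2.** There is $C_1$ with the following property. Fix $s\in\mathcal P$, a small $\delta$, and a sufficiently fine grid $s=s_0<\dots<s_J=p_1$ in $\mathcal P$. The event that $\sigma$ is good and some good $x$ satisfies
$$\rho_s(\sigma,x)\le\delta,\qquad\sum_{j<J}(s_{j+1}-s_j)\,\rho_{s_j}(\sigma,x)^2\ge C_1\varphi(\delta)\tag{6.1}$$
has $\mathsf P$-probability $e^{-\Omega(n)}$.

*Proof.* Let the mesh be at most $\tau\ll\varphi(\delta)$, and small enough that the Riemann sum of $B'$ is within $\tau$ of $B(p_1)-B(s)$. We will choose $r$ large and then $\eta$ small.

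*A codebook.* Condition on $G_s$. Choose a maximal set $\mathcal N$ of $s$-good configurations whose states are $\eta$-separated. Assign each $s$-good configuration to a member of $\mathcal N$ whose state is within $\eta$ of its own.

By (T2), the sets that (L) provides for distinct members are disjoint. By (3.1), the expected weight of all typical configurations is at most $q^ne^{o(n)}$. Hence
$$\mathbb E_{\mathsf Q}|\mathcal N|\le q^ne^{-nB(s)+o(n)}.\tag{6.2}$$
Apply (U) to each group from Lemma 6.1 and divide by (L). This shows that each $y\in\mathcal N$ has at most $e^{Cn\varphi(\delta)}$ members $y'$ with $\rho_s(y,y')\le2\delta$.

*Predicting the new factors.* For $y\in\mathcal N$, run $r$ BP steps on $G_{s_j}$. Start from $m_s(y)$ on old incidences and from $b_s(y)_v$ on new ones. Call the resulting beliefs $\hat b_j^y$.

On the limit tree, this computes a conditional expectation of the limiting beliefs, and its messages have law $T_{s_j}^r\pi_s$. By Lemma 2.3 and Lipschitz continuity of $r$ BP steps, we can choose $r$ and $\eta$ so that
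$$\|\hat b_j^y-b_{s_j}(x)\|\le\tau\quad\text{for all }j\text{ and all good }x\text{ assigned to }y.\tag{6.3}$$
In particular, by (U) at $p_1$, the good configurations assigned to $y$ have $G_{p_1}$-weight at most
$$e^{nB(p_1)+O(\tau n)}.\tag{6.4}$$

For the factor $e_t$ arriving between $s_j$ and $s_{j+1}$, put $z_t^y=z_{\hat b_j^y}$. This function is known before $e_t$ arrives. So under $\mathsf Q(\cdot\mid G_s)$, the product
$$M_{y,y'}=\prod_t\frac{\sqrt{z_t^y(e_t)z_t^{y'}(e_t)}}{\mathbb E_{\mathsf Q}\big[\sqrt{z_t^y(e_t)z_t^{y'}(e_t)}\,\big|\,\text{past}\big]}$$
has mean one.

Suppose good configurations assigned to $y$ and $y'$ satisfy (6.1). In the limit tree, the $G_{s_j}$-beliefs at a later factor have law $\pi_{s_j}^{\otimes k}$ tilted by $z$. Joint typicality, (6.3) and Lemma 2.4 therefore give
$$\sum_t\log z_t^y(e_t)=n(B(p_1)-B(s))+O(\tau n),$$
and likewise for $y'$.

For the denominators, use $2\sqrt{zz'}=z+z'-(\sqrt z-\sqrt{z'})^2$. Typical beliefs have $\mathbb E_{s_j}z_b=1+o(1)$, and only an $O(\tau)$ fraction of the free stubs is used within a block. So each denominator in block $j$ is at most $1-c\rho_{s_j}^2+O(\tau)$. Altogether,
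$$\log M_{y,y'}\ge n\big(B(p_1)-B(s)+cC_1\varphi(\delta)-O(\tau)\big).$$

Apply Markov's inequality and sum over $y'$. Then multiply by (6.4), and use (6.2) and (3.1). The Bethe terms cancel, and the event in question has probability at most
$$\exp\big(n[C\varphi(\delta)-cC_1\varphi(\delta)+O(\tau)]\big).$$
Take $C_1$ large. ∎

Call a good $\sigma$ **excellent** if (6.1) fails for all good $x$, for a slowly growing list that exhausts all $s\in\mathcal P$, small rational $\delta$ and admissible grids. The planted configuration is excellent with overwhelming probability.

**Proposition 6.3.** There is $\delta_1>0$ such that excellent $x,x'$ with $\|b_{p_1}(x)-b_{p_1}(x')\|\le\delta_1$ satisfy $\rho_{p_1}(x,x')=o(1)$, uniformly.

*Proof.* Take any sequence of such pairs. Pass to a subsequence along which $\rho_p(x,x')$ converges, to $\rho(p)$ say, for every $p\in\mathcal P$.

On the limit tree, the root beliefs form a martingale in $p$, which is $L^2$-continuous by Lemma 2.3. By joint typicality, $\rho$ extends continuously to $[p_0,p_1]$. Put $I(s)=\int_s^{p_1}\rho^2$. Excellence gives
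$$I(s)\le C_1\varphi(\rho(s))\quad\text{whenever }\rho(s)\text{ is small}.\tag{6.5}$$

Next we show that $\rho(p_0)$ is small when $\delta_1$ is. Given the limit tree at time $p_1$ with its arrival times, the root belief at time $p_0$ is a tail function of the colouring. The law of the colouring given the tail is determined by the variable beliefs at time $p_1$. So the earlier belief is a measurable function of the tree and the later beliefs.

Approximate this function in $L^2$ by a local Lipschitz function. Joint typicality transfers the approximation to both $x$ and $x'$. Hence $\rho(p_0)\to0$ as $\delta_1\to0$, and by (6.5) so does $I(p_0)$.

Since $I'=-\rho^2$, inequality (6.5) implies $-I'\ge cI\log^{1+a}(1/I)$ while $I$ is small and positive. Equivalently,
$$\frac d{ds}\log^{-a}(1/I)\le-ac .$$
If $\delta_1$ is small enough, $I$ therefore reaches zero strictly before $p_1$. By continuity, $\rho(p_1)=0$. ∎

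Call a collection of sets a **$\zeta$-family** if it satisfies (S2), (S4) and

- **(S5)** each member $C$ has a function $g_C$ on factors with $|g_C|\le1$, $\mathbb E_\lambda g_C=0$, and $\mathbb E_\lambda[\psi_e(x)g_C(e)]\ge\zeta$ for all $x\in C$.

**Proposition 6.4.** For some $\zeta>0$, one can assign to each $G_{p_1}$ a $\zeta$-family that covers $\sigma$ with $\mathsf P$-probability $1-e^{-\Omega(n)}$.

*Proof.* Join two excellent configurations if their Hamming distance is at most $\zeta n$, and take the connected components. Then (S2) holds. Write $\rho=\rho_{p_1}$.

For small $\zeta$, adjacent configurations have $\rho=o(1)$, by (T2) and Proposition 6.3. By Lemma 6.1, the excellent configurations in a small fixed $\rho$-ball around $x$ split into boundedly many groups of belief diameter at most $\delta_1$. Each group has $\rho$-diameter $o(1)$. A path from $x$ with steps $o(1)$ therefore cannot reach any fixed positive $\rho$-distance. So each component $C$ has $\rho$-diameter $o(1)$.

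Let $b^C$ be the beliefs of one member of $C$. On the limit tree, the conditional law of a colour given its belief is that belief. Hence, for every $x\in C$,
$$\mathbb E_{p_1}\big[\psi_e(x)(z_{b^C}-\mathbb E_{p_1}z_{b^C})\big]=\mathrm{Var}(z)+o(1),$$
and $\mathrm{Var}(z)>0$ by (2.1). The law underlying $\mathbb E_{p_1}$ has bounded density with respect to $\lambda$. This gives (S5).

For (S4), let $f_v$ be $b_v^C$ multiplied by the fraction of stubs of $v$ that are free. Put $M(x)=n^{-1}\sum_v(\delta_{x_v}-\mathbf u)f_v^T$. By Lemma 6.1(i), $\|b_{p_1}(x)-L_xb^C\|_{\rm free}=o(1)$ with $L_x$ bounded. By typicality,
$$\operatorname{tr}(M(x)L_x^T)=(1-p_1)(U(\pi_{p_1})-1/q)+o(1).$$
So $\|M(x)\|\ge c$. Now $\|M(x)\|^2=\langle F(x),A\rangle$, where $A=(\langle f_v,f_w\rangle/n)_{v,w}$ has norm at most $1$. This gives (S4).

The constant $\zeta$ does not depend on $(c_n)$. For each graph, choose the $\zeta$-family most likely to cover $\sigma$. The failure probability of this choice is eventually below $e^{-c_nn}$ for *every* $c_n\to0$. It is therefore $e^{-\Omega(n)}$. ∎

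## 7. Proofs of the theorems

We now allow all models satisfying (A1)–(A4). Under the planted law $\hat{\mathbb P}_\alpha$, the configuration $\sigma$ is uniform and the factors are Poisson with intensity $\alpha n\psi_e(\sigma)\lambda(de)$. Writing $\nu_\sigma$ for the colour frequencies,
$$\hat{\mathbb P}_\alpha(\sigma,G)=q^{-n}w(\sigma)\,e^{\alpha n(1-\xi(\nu_\sigma))}\,\mathbb P_\alpha(G).\tag{7.1}$$
By (A3), the exponential factor is at least $1$. For $\alpha<\alpha_{\rm cond}$, Markov's inequality thus gives the quiet planting principle of [AC]:

> **(QP)** A set of pairs $(G,\sigma)$ of planted probability $e^{-\Omega(n)}$ has $\mu_{\mathbf G}$-measure $e^{-\Omega(n)}$ w.h.p.

The set may also depend on independent auxiliary randomness.

### Proof of Theorem 1(a)

*Step 1: extracting the bounded-degree model.* For colourings, first keep each factor with probability $1-\theta$ and add $\mathrm{Po}(\theta\alpha n)$ uniform factors. This produces the planted model for $\psi^\theta$ without looking at $\sigma$. By Lemma 2.1, $\alpha$ is above its reconstruction threshold for small $\theta$. Property (S5) for $\psi^\theta$ implies (S5) for $\psi$. So in this step we may assume $\psi>0$.

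Order the factors at random, and give each slot a uniform stub of its variable. Accept a factor if its stubs are distinct and free, and stop after $\lfloor p_1Dn/k\rfloor$ acceptances. Each rejection has probability $O(d_2/D)$, and $p_1D\le d_2<k\alpha$. For large $D$, the procedure therefore finishes with probability $1-e^{-\Omega(n)}$.

The accepted factors follow the law $q^{-n}w(\sigma)\,\mathsf Q(G_{p_1})/\prod_t\xi_t$. Here $\xi_t=\xi(\nu_t)+O(1/n)$, and $\nu_t$ is the colour distribution of the free stubs. The drift of $\nu_t$ is Lipschitz and vanishes at $\mathbf u$. By Azuma's and Gronwall's inequalities, all $\nu_t$ stay within any fixed distance of $\mathbf u$ with probability $1-e^{-\Omega(n)}$.

Comparing with (3.1), events that are exponentially unlikely under $\mathsf P$ are exponentially unlikely here too. Proposition 6.4 now gives a $\zeta$-family, depending only on $G$ and auxiliary randomness, that covers $\sigma$ with probability $1-e^{-\Omega(n)}$. This holds for every $\alpha>\alpha_{\rm rec}$.

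*Step 2: the planted partition function.* Fix $\alpha'\in(\alpha,\alpha_{\rm cond})$. We claim that for each $\eta>0$,
$$\hat{\mathbb P}_{\alpha'}(Z>q^ne^{\eta n})=e^{-\Omega(n)}.\tag{7.2}$$
Let $\tilde Z\ge Z$ be the partition function with weights $\psi+\eta'$. Adding a factor changes $\log\tilde Z$ by $O(1)$. Its conditional mean given $\sigma$ is an $O(n)$-Lipschitz function of $\nu_\sigma$. So $n^{-1}\log\tilde Z$ concentrates exponentially under $\hat{\mathbb P}_{\alpha'}$.

Under $\mathbb P_{\alpha'}$, the event $\{\tilde Z\le q^ne^{2\alpha'\eta'n},\ Z\ge q^ne^{-o(n)}\}$ has probability $\Omega(1)$, by (A3), Markov's inequality and $\alpha'<\alpha_{\rm cond}$. By (7.1), its planted probability is at least $e^{-o(n)}$. Concentration gives (7.2) on taking $\eta'$ small.

*Step 3: the clusters are small.* Call a member $C$ of the family *heavy* if $\mu_G(C)\ge e^{-\eta n}$. There are at most $e^{\eta n}$ heavy members.

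Add a set $E$ of factors to raise the density to $\alpha'$. Say that $C$ *passes* if $\sum_{e\in E}g_C(e)\ge\zeta(\alpha'-\alpha)n/2$. By (S5), under the planted law the member containing $\sigma$ passes with probability $1-e^{-\Omega(n)}$. Under the null law, each member passes with probability at most $e^{-c_1n}$, where $c_1>0$ does not depend on $\eta$.

Restrict to $Z(G\cup E)\le q^ne^{\eta n}$ and $\xi(\nu_\sigma)\ge1-\eta$, and apply (7.1) and (7.2) at $\alpha'$. This gives
$$\hat{\mathbb P}_\alpha(\sigma\text{ lies in a heavy member})\le e^{-\Omega(n)}+e^{(2+\alpha')\eta n-c_1n}.$$
Choose $\eta$ small and discard the heavy members. By (QP), the rest satisfy (S1)–(S4) w.h.p., after decreasing $\zeta$. ∎

### Proof of Theorem 1(b)

Under $\hat{\mathbb P}_\alpha$, the frequency of each finite coloured neighbourhood concentrates exponentially around its broadcast probability, by bounded differences. By (QP), the same local limit holds for a sample $x$ from $\mu_{\mathbf G}$.

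Let $\mathcal F_{vw}$ be generated by the colours outside the $r$-balls of $v$ and $w$. For all but $o(n^2)$ pairs, these balls are disjoint trees and are conditionally independent. Non-reconstruction therefore gives, w.h.p.,
$$\sum_{v,w}\big\|\mathbb E[F_{vw}\mid\mathcal F_{vw}]\big\|_{L^2(\mu)}^2\le\eta_r+o(1),\qquad\text{where }\eta_r\to0.\tag{7.3}$$

Suppose $\mu_{\mathbf G}$ is $\zeta$-shattered. Let $A(x)=A_j$ on $C_j$, and $A(x)=0$ elsewhere. Let $x^{vw}$ be obtained by resampling the two balls. The pair $(x,x^{vw})$ is exchangeable. By (S1) and (S2), both lie in the same cluster with probability $1-o(1)$, on average over $v,w$. By Cauchy–Schwarz and (7.3),
$$\zeta-o(1)\le\mathbb E\sum_{v,w}A_{vw}(x)F_{vw}(x)=\mathbb E\sum_{v,w}A_{vw}(x)F_{vw}(x^{vw})+o(1)\le\sqrt{\eta_r}+o(1).$$
This is false for large $r$. ∎

### Proof of Theorem 2

In case (a), by stationarity, (S1) and (S2), the chain stays in one cluster up to time $t$ with probability at least $1-(1+nt)e^{-\zeta n}$. For $t\le e^{\zeta n/2}$, reversibility and (S4) give
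$$\mathrm{Corr}(t)=\mathbb E\big\|\mathbb E[F(X_{t/2})\mid X_0]\big\|^2\ge\big(\mathbb E\langle A(X_0),F(X_{t/2})\rangle\big)^2\ge\zeta^2-o(1).$$

In case (b), let $P_t$ be the semigroup and put $g=P_t(nF_{vw})$. By the spectral theorem, the Dirichlet form of $g$ is at most $1/t$. Suppose the two $r$-balls and their adjacent factors have at most $N$ nodes. Since $\psi>0$, the Poincaré inequality in these balls gives $\|g-\mathbb E[g\mid\mathcal F_{vw}]\|^2\le C_N/t$. Hence
$$\langle nF_{vw},g\rangle_\mu\le\|\mathbb E[nF_{vw}\mid\mathcal F_{vw}]\|+\sqrt{C_N/t}.$$
Average over $v,w$ and use (7.3), taking first $r$, then $N$, and then $t$ large. ∎

## References

- **[AC]** D. Achlioptas, A. Coja-Oghlan. Algorithmic barriers from phase transitions. FOCS 2008.
- **[AM]** D. Achlioptas, M. Molloy. The solution space geometry of random linear equations. *Random Structures Algorithms*, 2015.
- **[BC]** V. Bapst, A. Coja-Oghlan. Harnessing the Bethe free energy. *Random Structures Algorithms*, 2016.
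- **[BCHRV]** V. Bapst, A. Coja-Oghlan, S. Hetterich, F. Raßmann, D. Vilenchik. The condensation phase transition in random graph coloring. *Comm. Math. Phys.*, 2016.
- **[Bo]** L. Bowen. The ergodic theory of free group actions: entropy and the $f$-invariant. *Groups Geom. Dyn.*, 2010.
- **[BoC]** C. Bordenave, P. Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. *Probab. Theory Related Fields*, 2015.
- **[CGG+]** A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. Štefankovič, E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. ICALP 2022.
- **[DM]** A. Dembo, A. Montanari. Gibbs measures and phase transitions on sparse random graphs. arXiv:0910.5460.
- **[GP]** Y. Gu, Y. Polyanskiy. Non-linear log-Sobolev inequalities for the Potts semigroup and applications to reconstruction problems. *Comm. Math. Phys.*, 2023.
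- **[IKKM]** M. Ibrahimi, Y. Kanoria, M. Kraning, A. Montanari. The set of solutions of random XORSAT formulae. *Ann. Appl. Probab.*, 2015.
- **[JNZ]** S. P. Jordan, Q. T. Nguyen, L. Zhou. Regev's reduction reaches reconstruction. arXiv:2611.10283.
- **[KMRSZ]** F. Krzakala, A. Montanari, F. Ricci-Tersenghi, G. Semerjian, L. Zdeborová. Gibbs states and the set of solutions of random constraint satisfaction problems. *PNAS*, 2007.
- **[MM]** M. Mézard, A. Montanari. Reconstruction on trees and spin glass transition. *J. Stat. Phys.*, 2006.
- **[Mo]** M. Molloy. The freezing threshold for $k$-colourings of a random graph. STOC 2012.
- **[MP]** A. Makur, Y. Polyanskiy. Comparison of channels: criteria for domination by a symmetric channel. *IEEE Trans. Inform. Theory*, 2018.
- **[MRT]** A. Montanari, R. Restrepo, P. Tetali. Reconstruction and clustering in random constraint satisfaction problems. *SIAM J. Discrete Math.*, 2011.
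- **[MS]** A. Montanari, G. Semerjian. Rigorous inequalities between length and time scales in glassy systems. *J. Stat. Phys.*, 2006.
- **[PW]** Y. Polyanskiy, Y. Wu. Strong data-processing inequalities for channels and Bayesian networks. In *Convexity and Concentration*, 2017.
- **[SZ]** A. Sly, Y. Zhang. Reconstruction of colourings without freezing. arXiv:1610.02770.
- **[WYYZ]** C. Wang, Y. Yin, Y. Yu, Y. Zhang. Single-variable connectivity in random $k$-SAT. arXiv:2611.05981.
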